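\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbL}{\mathbb L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\toup}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}

\title[Quenched invariance principle on point processes]{Quenched invariance principle and homogenization for random walks on point processes}
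\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider reversible random walks, with jumps of unbounded range, on a stationary ergodic point process in $\R^d$. We prove that a finite mean square jump rate suffices for the quenched invariance principle: for almost every environment and every starting point, the rescaled walk converges to a possibly degenerate Brownian motion. No ellipticity, mixing or geometric assumption is made. In particular, the random conductance model on $\Z^d$ has a non-degenerate quenched Brownian limit in every dimension when the conductances and their inverses have finite mean. For a non-explosive walk, finiteness of the variational formula for the homogenized matrix already gives the quenched convergence of the finite-dimensional distributions and the homogenization of the massive Poisson equation. The main tool is a quenched maximal inequality for reversible jump processes. It also shows that the Kipnis--Varadhan invariance principle for reversible Markov chains holds from almost every starting point.
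\end{abstract}

\maketitle

\section{Introduction}
By the work of Kipnis and Varadhan \cite{KV} and of De Masi, Ferrari, Goldstein and Wick \cite{DFGW}, a reversible random walk in an ergodic environment satisfies an invariance principle under second moment conditions, once one averages over the environment. Two questions about what happens in a \emph{fixed} environment motivate this article.

The first concerns the starting point. Faggionato \cite[Theorems 4.1 and 4.4]{F1} considered walks on point processes such that the total jump rate $\lambda_0$ and the mean square jump rate $\lambda_2$ are integrable for the Palm distribution. For almost every environment she proved the homogenization of the massive Poisson equation and the convergence of the semigroup. An extra assumption, needed there for the strongest forms of convergence, was removed in \cite{F2}. These results involve an average over a macroscopic set of starting points. One would like to know whether the same hypotheses give the quenched invariance principle, that is, the convergence of the whole path from one given point. The second question is whether homogenization needs these moments at all, or only the finiteness of the variational formula for the homogenized matrix $D$.

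We answer both questions. Theorem \ref{teo1} gives the quenched invariance principle under the only moment condition that $\lambda_2$ is integrable. Theorems \ref{teo2} and \ref{teo3} treat every non-explosive walk with finite $D$. They give the quenched convergence of the finite-dimensional distributions, a criterion for the convergence of paths, and all the conclusions of \cite[Theorems 4.1 and 4.4]{F1}. The method is not tied to $\R^d$. Theorem \ref{teo4} shows that the invariance principle of \cite{KV} for reversible Markov chains holds from almost every starting point, a question raised in \cite{KV}. To our knowledge, for general ergodic chains this was known only under a stronger spectral condition \cite{DL,CP}.

Let us compare with earlier quenched invariance principles. For i.i.d.\ nearest-neighbor conductances the problem is solved (see \cite{SS,BB,MP,ABDH} and references therein). Mott random walk and Delaunay triangulations are treated in \cite{CFP,Rou} under quantitative assumptions on the point process. For ergodic nearest-neighbor conductances with $\bbE[\om_e^p]+\bbE[\om_e^{-q}]<\infty$, the condition $p=q=1$ was known to suffice for $d\leq 2$ \cite{Bi}, and was expected to suffice in all dimensions (see the survey \cite[Section 3.1]{A}). For $d\geq3$ the best condition we are aware of is $1/p+1/q<2/(d-1)$, due to Bella and Sch\"affner \cite{BS}, who improved on \cite{ADS}. With long jumps, Biskup, Chen, Kumagai and Wang \cite{BCKW} require $1/p+1/q<2/d$. This covers long-range percolation with exponent $s>2d$, and they conjecture the result for all $s>d+2$. We obtain $p=q=1$ in all dimensions, long jumps included, and with it the whole range $s>d+2$ (Corollary \ref{rcm}). Moments of order less than one are not enough \cite{BBT}.

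In this generality the corrector need not be sublinear everywhere \cite{BCKW}. As proposed in \cite[Section 2.4]{BCKW}, we prove that it is sublinear along the path of the walk. We start from the resolvent approximation of \cite{KV}, taken along dyadic scales (cf.\ \cite{MW}), and we use the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}. We weight the massive term of the resolvent equation by the local energy. This is an analytic counterpart of the time changes in \cite{BM,BCKW}. The new point is that, with this weight, the approximate corrector and the bracket of the approximating martingale can both be controlled up to errors that are \emph{summable} over dyadic scales. Summable annealed errors vanish in almost every environment. We use no Sobolev inequality, heat kernel bound or two-scale convergence. As in \cite{F1}, $D$ may be degenerate, and its positivity has to be checked model by model.

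\smallskip
{\bf Outline of the paper}. Sections \ref{setting} and \ref{objects} contain the assumptions and definitions. The main results are stated in Section \ref{results}, and examples are given in Section \ref{examples}. Section \ref{forms} introduces reversible jump processes on a general space. The core of the paper is Section \ref{maximal}, where we prove the quenched maximal inequality. The theorems are derived from it in Sections \ref{abstractIP}, \ref{proof12} and \ref{proof3}.

\section{Setting}\label{setting}
We work in the framework of \cite{F1} and keep most of its notation. We write $\ell$ for the Lebesgue measure and $e_1,\dots,e_d$ for the canonical basis of $\R^d$, $d\geq1$. We set $[y]_a:=\max\{-a,\min\{y,a\}\}$.

\subsection{Environment, jump rates and assumptions}
The group $\bbG=\R^d$ or $\Z^d$ acts measurably on a probability space $(\Om,\mathcal F,\cP)$ by maps $\theta_g$. It acts on $\R^d$ by $\tau_gx:=x+Vg$, where $V$ is an invertible matrix. We set $\Delta:=V[0,1)^d$. We are given a random measure
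\[
\mu_\om=\sum_{x\in\hat\om}n_x(\om)\delta_x,\qquad 0<n_x(\om)<\infty,
\]
whose support $\hat\om\subset\R^d$ is locally finite. We are also given jointly measurable rates $r_{x,y}(\om)\in[0,\infty)$, which vanish unless $x,y$ are distinct points of $\hat\om$.

\smallskip
\noindent{\bf Assumptions}. \emph{After discarding a translation invariant null set, we assume:
\begin{itemize}
\item[(H1)] $\cP$ is invariant and ergodic for $(\theta_g)_{g\in\bbG}$;
\item[(H2)] the intensity $m:=\bbE[\mu_\om(\Delta)]/\ell(\Delta)$ lies in $(0,\infty)$;
\item[(H3)] $\mu_{\theta_g\om}(\cdot)=\mu_\om(\tau_g\,\cdot)$ and $r_{x,y}(\theta_g\om)=r_{\tau_gx,\tau_gy}(\om)$;
\item[(H4)] $c_{x,y}(\om):=n_x(\om)r_{x,y}(\om)$ is symmetric in $x,y\in\hat\om$;
\item[(H5)] the graph on $\hat\om$ formed by the pairs with $c_{x,y}(\om)>0$ is connected;
\item[(H6)] $r_x(\om):=\sum_y r_{x,y}(\om)<\infty$ for all $x\in\hat\om$.
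\end{itemize}}
Here (H1),\dots,(H5) are (A1), (A2), (A4), (A5), (A6) of \cite{F1}, and (H6) is needed to define the walk. We do not assume (A3), (A8), (A9) of \cite{F1}, which concern freeness of the action, separability and density fluctuations.

\subsection{Reduction to $\R^d$--actions}
If $\bbG=\R^d$, we reparametrize the action so that $V$ is the identity. If $\bbG=\Z^d$, we use the suspension of \cite[Section 6]{F1}. Write $x=Vg(x)+\beta(x)$ with $g(x)\in\Z^d$ and $\beta(x)\in\Delta$. On $\Om\times\Delta$, with the probability $\cP\otimes\ell/\ell(\Delta)$, define
\begin{gather*}
\bar\theta_x(\om,a):=(\theta_{g(x+a)}\om,\beta(x+a)),\\
\mu_{(\om,a)}:=\mu_\om(\cdot+a),\qquad r_{x,y}(\om,a):=r_{x+a,y+a}(\om).
\end{gather*}
This is an $\R^d$--model that satisfies our assumptions, with the same intensity. By definition, the Palm distribution and the homogenized matrix of the $\Z^d$--model are those of its suspension. The medium $(\om,a)$ is the medium $\om$ translated by $-a$. The almost sure properties proved or used below are unaffected by such a translation, so they pass to $\om$ by Fubini's theorem. Outside the examples we therefore take $\bbG=\R^d$ and $\tau_gx=x+g$.

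\subsection{Palm distribution}
The Palm distribution is the probability measure on $\Om_0:=\{\om:0\in\hat\om\}$ given by
\begin{equation}\label{palm}
\cP_0(B):=\frac1{m\ell(U)}\,\bbE\Big[\int_U d\mu_\om(x)\,\one_B(\theta_x\om)\Big],
\end{equation}
for any Borel set $U$ with $0<\ell(U)<\infty$. Its expectation is $\bbE_0$. For walks on subsets of $\Z^d$ it is identified with $n_0\,d\cP/\bbE[n_0]$. Letting $U$ run over unit cubes in \eqref{palm}, we see that
\begin{equation}\label{null}
\cP_0(B)=1\quad\Longleftrightarrow\quad\cP\big(\theta_x\om\in B\ \ \forall x\in\hat\om\big)=1 .
\end{equation}
The event on the right is translation invariant. On $\Om_0$ we set
\[
\lambda_k(\om):=\sum_{z\in\hat\om}r_{0,z}(\om)|z|^k .
\]
Since $\hat\om$ is locally finite, $\lambda_2(\om)<\infty$ implies $\lambda_0(\om)<\infty$. Hence (H6) is automatic when $\lambda_2\in L^1(\cP_0)$.

\section{Random walk, homogenized matrix, massive Poisson equation}\label{objects}

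\subsection{Random walk and homogenized matrix}
Let $X_t$ be the continuous-time chain on $\hat\om$ with rates $r_{x,y}(\om)$, and let $P^\om_x$ be its law when $X_0=x$. We call the walk \emph{non-explosive} if, for $\cP$--a.a.\ $\om$ and all $x\in\hat\om$, it a.s.\ makes finitely many jumps in finite time. For a function $g$ on $\Om_0$ we set $\nabla g(\om,z):=g(\theta_z\om)-g(\om)$.

\begin{Definition}\label{defD}
For $a\in\R^d$ let
\begin{equation}\label{varD}
q(a):=\inf_{g}\frac12\,\bbE_0\Big[\sum_{z\in\hat\om}r_{0,z}(\om)\big(a\cdot z+\nabla g(\om,z)\big)^2\Big]\in[0,\infty],
\end{equation}
where $g$ varies among all measurable functions $\Om_0\to\R$. We say that \emph{$D$ is finite} if $q(a)<\infty$ for all $a$. In this case the \emph{homogenized matrix} $D$ is the symmetric matrix with $a\cdot Da=q(a)$.
\end{Definition}

Thus $D$ is finite if and only if some measurable $\psi:\Om_0\to\R^d$ satisfies
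\begin{equation}\label{psi}
\bbE_0\Big[\sum_{z\in\hat\om}r_{0,z}(\om)\,|z+\nabla\psi(\om,z)|^2\Big]<\infty .
\end{equation}
We check in Section \ref{proof12} that $q$ is then a quadratic form. If $\lambda_2\in L^1(\cP_0)$, one can take $\psi=0$. In that case truncation shows that bounded functions $g$ suffice in \eqref{varD}, so $D$ is the matrix of \cite{F1}. We write $W$ for the Brownian motion with covariance matrix $2D$, started at the origin.

\subsection{Massive Poisson equation and homogenized equation}
For $\e>0$ set $\mu^\e_\om:=\e^d\sum_{x\in\hat\om}n_x(\om)\delta_{\e x}$ and
\[
\cE^\e_\om(u,v):=\frac{\e^{d-2}}2\sum_{x,y\in\hat\om}c_{x,y}(\om)\big(u(\e y)-u(\e x)\big)\big(v(\e y)-v(\e x)\big).
\]
The scalar products of $L^2(\mu^\e_\om)$ and $L^2(m\,dx)$ are denoted by $\la\cdot,\cdot\ra_\e$ and $\la\cdot,\cdot\ra$. Let $H^{1,{\rm f}}_{\om,\e}$ be the closure of the finitely supported functions on $\e\hat\om$ for the norm $(\la u,u\ra_\e+\cE^\e_\om(u,u))^{1/2}$. With this domain, $\cE^\e_\om$ is the Dirichlet form of $(\e X_{t/\e^2})_{t\geq0}$ (see \cite[Section 3.3]{F1}). We call $\bbL^\e_\om$, $P^\e_{\om,t}$ and $R^\e_{\om,\lambda}$ its generator, semigroup and resolvent. For $\lambda>0$ and $f_\e\in L^2(\mu^\e_\om)$, the weak solution of $-\bbL^\e_\om u_\e+\lambda u_\e=f_\e$ is $u_\e=R^\e_{\om,\lambda}f_\e\in H^{1,{\rm f}}_{\om,\e}$. It is characterized by
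\begin{equation}\label{eq1}
\cE^\e_\om(u_\e,v)=\la f_\e-\lambda u_\e,v\ra_\e\qquad\forall v\in H^{1,{\rm f}}_{\om,\e}.
\end{equation}

Let $\nabla_*$ be the weak gradient along the range of $D$. Let $H^1_*$ be the space of $u\in L^2(m\,dx)$ with $\nabla_*u$ square integrable, and set $\cE(u,v):=m\int\nabla_*u\cdot D\nabla_*v\,dx$. We call $P_t$ and $R_\lambda$ the semigroup and resolvent of $W$. The weak solution of $-\nabla_*\cdot D\nabla_*u+\lambda u=f$ is $u=R_\lambda f\in H^1_*$, characterized by
\begin{equation}\label{eq2}
\cE(u,v)=\la f-\lambda u,v\ra\qquad\forall v\in H^1_* .
\end{equation}

\subsection{Weak and strong convergence}
Let $v_\e\in L^2(\mu^\e_\om)$ satisfy $\limsup_{\e\downarrow0}\la v_\e,v_\e\ra_\e<\infty$, and let $v\in L^2(m\,dx)$. We write $v_\e\toup v$ if $\la v_\e,\varphi\ra_\e\to\la v,\varphi\ra$ for all $\varphi\in C_c(\R^d)$. We write $v_\e\to v$ if $\la v_\e,g_\e\ra_\e\to\la v,g\ra$ whenever $g_\e\toup g$.

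\section{Main results}\label{results}
Convergence of processes refers to the Skorohod topology on $D([0,\infty),\R^d)$.

\begin{Theorem}\label{teo1}
Assume (H1),\dots,(H5) and $\lambda_2\in L^1(\cP_0)$. Then the walk is non-explosive. Moreover, for $\cP$--a.a.\ $\om$ and every $x\in\hat\om$,
\begin{equation}\label{qip}
(\e X_{t/\e^2})_{t\geq0}\Longrightarrow(W_t)_{t\geq0}\qquad\text{under $P^\om_x$, as $\e\downarrow0$.}
\end{equation}
\end{Theorem}

The next two theorems assume no moment of the rates.

\begin{Theorem}\label{teo2}
Assume (H1),\dots,(H6) and that $D$ is finite.
\begin{itemize}
\item[(i)] If the walk is non-explosive, then for $\cP$--a.a.\ $\om$ and every $x\in\hat\om$ the limit \eqref{qip} holds for the finite-dimensional distributions.
\item[(ii)] Suppose that some $\psi$ as in \eqref{psi} satisfies $|\psi|\leq\Psi$, where $\Psi:\Om_0\to[0,\infty)$ is measurable and
\begin{equation}\label{major}
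\bbE_0\Big[\sum_{z\in\hat\om}r_{0,z}(\om)\,\nabla\Psi(\om,z)^2\Big]<\infty .
\end{equation}
Then all the conclusions of Theorem \ref{teo1} hold.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{teo3}
Assume (H1),\dots,(H6), that $D$ is finite and that the walk is non-explosive. Then there is a translation invariant measurable set $\Om_{\rm typ}$, with $\cP(\Om_{\rm typ})=1$, such that the following holds for all $\om\in\Om_{\rm typ}$, $\lambda>0$ and $t\geq0$. Below, $u_\e$ and $u$ solve \eqref{eq1} and \eqref{eq2}.
\begin{itemize}
\item[(i)] {\bf Solutions}. If $f_\e\toup f$, then $u_\e\toup u$. If $f_\e\to f$, then $u_\e\to u$.
\item[(ii)] {\bf Flows and energies}. If $f_\e\toup f$, then $\cE^\e_\om(u_\e,u_\e)$ stays bounded and $\cE^\e_\om(u_\e,\varphi)\to\cE(u,\varphi)$ for all $\varphi\in C^1_c(\R^d)$. If $f_\e\to f$, then $\cE^\e_\om(u_\e,g_\e)\to\cE(u,g)$ whenever $H^{1,{\rm f}}_{\om,\e}\ni g_\e\toup g\in H^1_*$, and in particular $\cE^\e_\om(u_\e,u_\e)\to\cE(u,u)$.
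\item[(iii)] {\bf Semigroups and resolvents}. For $f\in C_c(\R^d)$ we have $P^\e_{\om,t}f\to P_tf$ and $R^\e_{\om,\lambda}f\to R_\lambda f$. Moreover, for $p=1,2$,
\[
\|P^\e_{\om,t}f-P_tf\|_{L^p(\mu^\e_\om)}+\|R^\e_{\om,\lambda}f-R_\lambda f\|_{L^p(\mu^\e_\om)}\to0 .
\]
\item[(iv)] {\bf Pointwise convergence}. For $f$ bounded and continuous and every $x\in\hat\om$, we have $P^\e_{\om,t}f(\e x)\to P_tf(0)$ and $R^\e_{\om,\lambda}f(\e x)\to R_\lambda f(0)$.
\end{itemize}
\end{Theorem}

Our last result concerns a Markov chain $(\xi_n)_{n\geq0}$ on an arbitrary measurable space, with kernel $Q$ and reversible probability $\pi$. The chain is \emph{ergodic} if $Q\one_B=\one_B$ $\pi$--a.e.\ forces $\pi(B)\in\{0,1\}$. For $f\in L^2(\pi)$, let $\|f\|_{-1}\in[0,\infty]$ be the smallest $C$ such that $|\pi(fg)|\leq C\,\pi(g\,(g-Qg))^{1/2}$ for all bounded measurable $g$, with $\|f\|_{-1}=\infty$ if there is none. The hypothesis of \cite{KV} is $\|f\|_{-1}<\infty$.

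\begin{Theorem}\label{teo4}
Let the chain be reversible and ergodic, and let $f\in L^2(\pi)$ satisfy $\|f\|_{-1}<\infty$. Then, for $\pi$--a.e.\ starting point, the process $\big(n^{-1/2}\sum_{j<\lfloor nt\rfloor}f(\xi_j)\big)_{t\geq0}$ converges in law to the Brownian motion with variance $2\|f\|_{-1}^2-\pi(f^2)$.
\end{Theorem}

\section{Some examples}\label{examples}

\subsection{Random conductance model on $\Z^d$}
\begin{Corollary}\label{rcm}
Let $d\geq1$. Let $\om_{x,y}=\om_{y,x}\geq0$, for $x\neq y$ in $\Z^d$, be stationary and ergodic conductances with
\[
\bbE\Big[\sum_{z}\om_{0,z}|z|^2\Big]<\infty,\qquad \bbE[1/\om_{0,e_i}]<\infty\quad(i=1,\dots,d).
\]
Then the variable speed, constant speed and discrete-time walks satisfy the quenched invariance principle, each with a deterministic non-degenerate covariance matrix.
\end{Corollary}
\begin{proof}
Take $c_{x,y}=\om_{x,y}$, with $n_x=1$ for the first walk and $n_x=\sum_y\om_{x,y}$ for the second. Theorem \ref{teo1} applies to both. The third walk is the second one observed at the jump times of a rate one Poisson process, so it has the same limit. For bounded $g$, stationarity gives $a_i=\bbE[a_i+\nabla g(\om,e_i)]$. Keeping only $z=\pm e_i$ in \eqref{varD} and using the Schwarz inequality, we get $m\,a\cdot Da\geq\sum_ia_i^2/\bbE[1/\om_{0,e_i}]$.
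\end{proof}

In long-range percolation the edges $\{x,y\}$ are present independently, with probability $\mathfrak p(y-x)$. If $\mathfrak p(z)=1$ for $|z|=1$, the corollary applies whenever $\sum_z\mathfrak p(z)|z|^2<\infty$. This includes $\mathfrak p(z)=|z|^{-s+o(1)}$ for every $s>d+2$.

\subsection{Mott random walk and other walks on point processes}
Theorem \ref{teo1} applies to all the models in \cite[Section 5]{F1}. For instance, the rates of Mott random walk are bounded by $e^{-|x-y|}$. This walk therefore satisfies \eqref{qip} on every stationary ergodic marked simple point process of positive intensity with $\bbE[|\hat\om\cap[0,1]^d|^2]<\infty$.

\subsection{Conductances without moments}
Take stationary ergodic nearest-neighbor conductances in $[0,\infty)$ whose positive edges form a unique infinite cluster, and consider the variable speed walk on this cluster. Let $C_x$ be the cluster of $x$ formed by the edges with conductance larger than $K$. Suppose that $\bbE[({\rm diam}\,C_0)^2]<\infty$ for some $K$. Let $\psi$ be the barycenter of $C_0$ and $\Psi:={\rm diam}\,C_0$. Both $z+\nabla\psi$ and $\nabla\Psi$ vanish when $\om_{0,z}>K$, and both are bounded by $1+{\rm diam}\,C_0+{\rm diam}\,C_z$. Hence Theorem \ref{teo2}--(ii) applies. For i.i.d.\ conductances the condition holds as soon as $\cP(\om_e>K)<1/(2d)$, by counting paths. This recovers the convergence proved in \cite{ABDH} for this walk, though not the positivity of $D$.

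\subsection{Sharpness of the assumptions}
In Theorem \ref{teo1}, $L^1$ cannot be replaced by $L^p$ with $p<1$, by \cite{BBT}. Nor can $\lambda_2$ be replaced by $\lambda_k$ with $k<2$. Indeed, for the deterministic rates $r_{x,y}=|x-y|^{-d-2}$ on $\Z^d$ all these $\lambda_k$ are finite, while $X$ has independent increments of infinite variance, so $X_t/\sqrt t$ is not tight.

In Theorem \ref{teo2}--(i) the paths need not converge. Take $d=1$, $\bbG=\Z$, and i.i.d.\ variables $(L_k)_{k\in\Z}$ with $\cP(L_k>u)=u^{-1/2}$ for $u\geq1$. Give unit mass to the points of $\hat\om:=\Z\cup\{k+L_k:k\in\Z\}$. Put unit conductances between consecutive integers, and between $k$ and $k+L_k$. Then $m=2$ and $\lambda_0\leq3$. Condition \eqref{psi} holds if $\psi$ is $-L_k$ at $k+L_k$ and zero at the integers.

By the Borel--Cantelli lemma, a.s.\ for all large $n$ each of $[-n,-1]$ and $[1,n]$ contains a site $k$ with $L_k>n^{3/2}$. From the origin, the walk reaches one of these two sites in mean time at most $n^2$. It then jumps to $k+L_k$ within one time unit with probability at least $(1-e^{-3})/3$. So, with probability bounded away from zero, a jump longer than $n^{3/2}$ occurs before time $2n^2+1$. The rescaled paths are therefore not tight.

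\section{Reversible jump processes and square integrable forms}\label{forms}
Sections \ref{forms}, \ref{maximal} and \ref{abstractIP} take place in the following general setting. We are given:
\begin{itemize}
\item a probability space $(S,\pi)$ and a measurable space $Z$ of \emph{labels};
\item a kernel $r(\om,dz)$ from $S$ to $Z$, with $\lambda_0(\om):=r(\om,Z)<\infty$;
\item a measurable involution $\iota(\om,z)=(\om^z,z^*)$ of $S\times Z$.
\end{itemize}
The process $(\om_t)_{t\geq0}$ jumps from $\om$ to $\om^z$ at rate $r(\om,dz)$. The labels are part of the trajectory, so jumps with $\om^z=\om$ are recorded too. We write $P_\om$, $E_\om$ for the process started at $\om$, and $P_\pi$, $E_\pi$ for the process started from $\pi$. We set
\[
\nu(d\om,dz):=\pi(d\om)\,r(\om,dz),\qquad \nabla g(\om,z):=g(\om^z)-g(\om).
\]
The measure $\nu$ is $\sigma$--finite. We assume:
\begin{itemize}
\item[(R1)] $\iota$ preserves $\nu$;
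\item[(R2)] $P_\pi$--a.s.\ the process does not explode;
\item[(R3)] if $\nabla g=0$ $\nu$--a.e., then $g$ is $\pi$--a.e.\ constant.
\end{itemize}

\begin{Lemma}\label{rev}
Under (R1) and (R2), $P_\pi$ is stationary. On each interval $[0,t]$ it is invariant under time reversal, where each jump $(\om,z)$ is replaced by $\iota(\om,z)$. If (R3) also holds, then $(\om_t)_{t\geq0}$ is ergodic.
\end{Lemma}
\begin{proof}
For $F\geq0$ on $S\times Z$ let $K_Fg(\om):=\int r(\om,dz)F(\om,z)g(\om^z)$. By (R1), $\pi(g'K_Fg)=\pi(gK_{F\circ\iota}\,g')$ for $g,g'\geq0$. Hence
\[
\pi(K_{F_1}\cdots K_{F_n}1)=\pi(K_{F_n\circ\iota}\cdots K_{F_1\circ\iota}1).
\]
In other words, the measure $\pi\otimes r\otimes\dots\otimes r$ on strings of $n$ consecutive jumps is invariant under reversal. Take its product with the Lebesgue measure on the jump times. With respect to this product, the restriction of $P_\pi$ to trajectories with $n$ jumps in $[0,t]$ has density $\exp\{-\int_0^t\lambda_0(\om_s)ds\}$, which is also invariant. Summing over $n$ and using (R2) gives the invariance under reversal. In particular $\om_t$ has law $\pi$, so $P_\pi$ is stationary.

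An invariant event of a stationary Markov process is a.s.\ of the form $\{\om_0\in B\}$, with $\one_B(\om_t)=\one_B(\om_0)$ a.s.\ for each $t$. Since paths are piecewise constant, $\one_B$ a.s.\ does not change at the first jump. So $\nabla\one_B=0$ $\nu$--a.e., and (R3) gives $\pi(B)\in\{0,1\}$.
\end{proof}

By stationarity, the process a.s.\ never visits a given $\pi$--null set and never uses a jump from a given $\nu$--null set. So functions defined almost everywhere can be evaluated along the path, under $P_\pi$ and under $P_\om$ for $\pi$--a.e.\ $\om$. By Birkhoff's theorem, if $F\in L^1(\pi)$, then for $\pi$--a.e.\ $\om$
\begin{equation}\label{birk}
\lim_{t\to\infty}\frac1t\int_0^tF(\om_s)ds=\pi(F)\qquad P_\om\text{--a.s.}
\end{equation}

\subsection{Forms and divergence}
A \emph{form} is a measurable function $b:S\times Z\to\R$. We write $\|\cdot\|_\nu$ and $\la\cdot,\cdot\ra_\nu$ for the norm and scalar product of $L^2(\nu)$. We set
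\[
\Gamma(b)(\om):=\int r(\om,dz)\,b(\om,z)^2,\qquad \dv b(\om):=\int r(\om,dz)\,b(\om,z).
\]
Thus $\pi(\Gamma(b))=\|b\|_\nu^2$. If $b\in L^2(\nu)$, the integral defining $\dv b$ converges absolutely $\pi$--a.e., because $\lambda_0<\infty$.

Let $\cH:=\{h\in L^2(\nu):h\circ\iota=-h\}$ be the space of antisymmetric square integrable forms. Let $\cH_{\rm pot}\subset\cH$ be the closure of the set of gradients $\nabla g\in L^2(\nu)$ with $g$ bounded, and let $\Pi$ be the orthogonal projection onto it. Since $|\nabla[g]_n|\leq|\nabla g|$, dominated convergence gives
\begin{equation}\label{trunc}
g:S\to\R\text{ measurable and }\nabla g\in L^2(\nu)\quad\Longrightarrow\quad\nabla g\in\cH_{\rm pot}.
\end{equation}
We call $\varphi:S\to\R$ a \emph{test function} if it is bounded, measurable and zero outside $\{\lambda_0\leq n\}$ for some $n$. For such $\varphi$, (R1) gives $\nabla\varphi\in\cH$ and
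\begin{equation}\label{parts}
\la h,\nabla\varphi\ra_\nu=-2\,\pi(\varphi\dv h)\qquad\forall h\in\cH .
\end{equation}

\subsection{Additive functionals}
Let $A_t(b)$ be the sum of $b(\om_{s-},z_s)$ over the jump times $s\leq t$, where $z_s$ is the label of the jump. Note that $A_t(\nabla g)=g(\om_t)-g(\om_0)$. We set
\[
M_t(b):=A_t(b)-\int_0^t\dv b(\om_s)ds .
\]
We use two standard facts on compensated sums of jumps. If $\int r(\om,dz)|b(\om,z)|<\infty$ $\pi$--a.e., then $M(b)$ is a local martingale under $P_\om$ for $\pi$--a.e.\ $\om$. If $b\in L^2(\nu)$, then it is a square integrable martingale, under $P_\pi$ and under $\pi$--a.e.\ $P_\om$, with predictable bracket $\int_0^t\Gamma(b)(\om_s)ds$.

The following annealed bound is the Lyons--Zheng estimate \cite{LZ}. It does not use (R3).

\begin{Lemma}\label{LZ}
For $h\in\cH$ and $t>0$,
\[
E_\pi\Big[\sup_{s\leq t}A_s(h)^2\Big]\leq7t\|h\|_\nu^2,\qquad
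E_\pi\Big[\sup_{s\leq t}\Big(\int_0^s\dv h(\om_u)du\Big)^2\Big]\leq7t\|h\|_\nu^2 .
\]
\end{Lemma}
\begin{proof}
Let $I_s:=\int_0^s\dv h(\om_u)du$, and let $\hat M$ be the functional $M(h)$ of the trajectory reversed on $[0,t]$. If $s$ is not a jump time, antisymmetry gives
\[
M_s(h)=A_s(h)-I_s,\qquad \hat M_t-\hat M_{t-s}=-A_s(h)-I_s .
\]
By Lemma \ref{rev}, $\hat M$ has the law of $M(h)$. By Doob's inequality, the suprema over $s\leq t$ of the absolute values of the two left-hand sides have $L^2(P_\pi)$--norm at most $2\sqrt t\|h\|_\nu$ and $3\sqrt t\|h\|_\nu$. It remains to solve for $A_s(h)$ and $I_s$ and to note that $(5/2)^2\leq7$.
\end{proof}

\section{A quenched maximal inequality}\label{maximal}
The next result is an asymptotic version of Lemma \ref{LZ} for a fixed starting point.

\begin{Proposition}\label{key}
Let $h\in\cH$. For $\pi$--a.e.\ $\om$ and all $a>0$,
\[
\limsup_{t\to\infty}P_\om\Big(\sup_{s\leq t}|A_s(h)|>a\sqrt t\Big)\leq\frac{2\|h\|_\nu^2}{a^2}.
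\]
\end{Proposition}

\subsection{Roadmap of the proof}
On the time scale $2^k$ we add to $h$ the gradient of an approximate corrector $v_k$. Lemma \ref{corr} attaches to $v_k$ a number $\eta_k$, with $\sum_k\eta_k<\infty$. Lemma \ref{small} shows that $v_k$ is $o(2^{k/2})$ along the path up to time $2^k$. As a consequence, $A(h)$ is close to the martingale $M(h+\nabla v_k)$. The bracket of this martingale is not controlled by \eqref{birk}, because the integrand changes with $k$. Lemma \ref{bracket} compares it with the bracket of $M(h)$, to which \eqref{birk} does apply.

In both lemmas the errors have annealed second moment $O(\eta_k)$. We pass to a fixed starting point through the following consequence of Tonelli's theorem:
\begin{equation}\label{tonelli}
Y_k\geq0,\ \ \sum_kE_\pi[Y_k]<\infty\quad\Longrightarrow\quad E_\om[Y_k]\to0\ \text{ for $\pi$--a.e.\ $\om$}.
\end{equation}

\subsection{Approximate correctors}
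We fix $h\in\cH$ for the rest of the section and introduce the weight
\[
\rho:=1+\Gamma(h)\in L^1(\pi).
\]
Let $\cD$ be the space of functions $v$ with $\pi(\rho v^2)+\|\nabla v\|_\nu^2<\infty$. With this squared norm $\cD$ is a Hilbert space. Indeed, by (R1), convergence $\pi$--a.e.\ of functions implies convergence $\nu$--a.e.\ of their gradients. All test functions belong to $\cD$. For an integer $k\geq0$, let $v_k$ be the unique minimizer on $\cD$ of the coercive quadratic functional
\[
J_k(v):=\tfrac12\|h+\nabla v\|_\nu^2+2^{-k}\pi(\rho v^2).
\]
We set $w_k:=h+\nabla v_k\in\cH$ and $\eta_k:=2^{-k}\pi(\rho v_k^2)$. The Euler--Lagrange equation reads
\begin{equation}\label{EL}
\tfrac12\la w_k,\nabla\varphi\ra_\nu+2^{-k}\pi(\rho v_k\varphi)=0\qquad\forall\varphi\in\cD .
\end{equation}

\begin{Lemma}\label{corr}
We have $\dv w_k=2^{-k}\rho v_k$ $\pi$--a.e., and $\sum_{k\geq0}\eta_k\leq\|h\|_\nu^2$.
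\end{Lemma}
\begin{proof}
The identity follows from \eqref{EL} and \eqref{parts}, as $\varphi$ varies among test functions. For the sum, observe that
\[
\min J_{k+1}\leq J_{k+1}(v_k)=\min J_k-\eta_k/2 .
\]
Since $J_k\geq0$, this gives $\sum_k\eta_k\leq2\min J_0\leq2J_0(0)=\|h\|_\nu^2$.
\end{proof}

\subsection{Cut-off for the approximate correctors}
Let
\[
V_k:=2^{-k/2}\sup_{s\leq2^k}|v_k(\om_s)| .
\]

\begin{Lemma}\label{small}
For $\pi$--a.e.\ $\om$ we have $\lim_{k}E_\om[V_k^2]=0$.
\end{Lemma}
\begin{proof}
We use Stampacchia's truncation. Fix $\delta>0$, and set $a_k:=\delta2^{k/2}$ and $u_k:=v_k-[v_k]_{a_k}$. The map $y\mapsto y-[y]_{a_k}$ is nondecreasing, $1$--Lipschitz and zero on $[-a_k,a_k]$. Therefore $u_k\in\cD$, $u_kv_k\geq0$ and $(\nabla u_k)^2\leq\nabla v_k\nabla u_k$. Taking $\varphi=u_k$ in \eqref{EL}, we get
\[
\|\nabla u_k\|_\nu^2\leq\la\nabla v_k,\nabla u_k\ra_\nu\leq-\la h,\nabla u_k\ra_\nu .
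\]
The form $\nabla u_k$ vanishes at $(\om,z)$ unless $|v_k(\om)|>a_k$ or $|v_k(\om^z)|>a_k$. By the Schwarz inequality, (R1) and the bound $\Gamma(h)\leq\rho$, it follows that
\[
\|\nabla u_k\|_\nu^2\leq2\,\pi\big(\Gamma(h)\one_{\{|v_k|>a_k\}}\big)\leq2a_k^{-2}\pi(\rho v_k^2)=2\delta^{-2}\eta_k .
\]
We also have $\pi(u_k^2)\leq2^k\eta_k$. Since $u_k(\om_s)=u_k(\om_0)+A_s(\nabla u_k)$, Lemma \ref{LZ} yields
\[
E_\pi[Y_k]\leq(2+28\delta^{-2})\,\eta_k,\qquad\text{where }Y_k:=2^{-k}\sup_{s\leq2^k}u_k(\om_s)^2 .
\]
By Lemma \ref{corr} and \eqref{tonelli}, $E_\om[Y_k]\to0$ for $\pi$--a.e.\ $\om$. As $V_k\leq\delta+Y_k^{1/2}$, we obtain $\limsup_kE_\om[V_k^2]\leq\delta^2$. We conclude by letting $\delta\downarrow0$ along a sequence.
\end{proof}

\subsection{The bracket of the approximating martingale}
For $\kappa>0$ we define the stopping time
\[
\sigma_k:=2^k\wedge\inf\Big\{s\geq0:\int_0^s\Gamma(h)(\om_u)du\geq\kappa2^k\Big\}.
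\]

\begin{Lemma}\label{bracket}
For $\pi$--a.e.\ $\om$ and all $\kappa>0$,
\[
\limsup_{k\to\infty}2^{-k}E_\om\Big[\int_0^{\sigma_k}\Gamma(w_k)(\om_s)ds\Big]\leq\kappa .
\]
\end{Lemma}
\begin{proof}
Consider the antisymmetric form
\[
b_k(\om,z):=h(\om,z)\big(v_k(\om)+v_k(\om^z)\big).
\]
By (R1) and the choice of $\rho$,
\[
\|b_k\|_\nu^2\leq4\,\pi\big(\Gamma(h)v_k^2\big)\leq4\cdot2^k\eta_k .
\]
Let $B_k:=2^{-k}\sup_{s\leq2^k}|\int_0^s\dv b_k(\om_u)du|$. Lemma \ref{LZ} gives $E_\pi[B_k^2]\leq28\eta_k$. By Lemma \ref{corr} and \eqref{tonelli},
\begin{equation}\label{Bk}
E_\om[B_k]\to0\qquad\text{for $\pi$--a.e.\ $\om$}.
\end{equation}

We now compare $\Gamma(w_k)$ with $\Gamma(h)$. Since $w_k=h+\nabla v_k$, at each point $(\om,z)$ we have
\begin{align*}
w_k^2&=h^2+2w_k\nabla v_k-(\nabla v_k)^2,\\
w_k\nabla v_k&=w_k\big(v_k(\om)+v_k(\om^z)\big)-2v_k(\om)w_k=b_k+\nabla(v_k^2)-2v_k(\om)w_k .
\end{align*}
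We integrate these identities with respect to $r(\om,dz)$. For $\pi$--a.e.\ $\om$ every term is integrable, since this measure is finite and $h(\om,\cdot)$, $\nabla v_k(\om,\cdot)$ are square integrable for it. By Lemma \ref{corr}, $v_k\dv w_k\geq0$. Hence
\begin{equation}\label{pointwise}
\Gamma(w_k)\leq\Gamma(h)+2\dv b_k+2\dv\nabla(v_k^2)\qquad\pi\text{--a.e.}
\end{equation}

The process $N:=M(\nabla(v_k^2))$ is a local martingale under $\pi$--a.e.\ $P_\om$. For $s\leq2^k$,
\[
\int_0^s\dv\nabla(v_k^2)(\om_u)du=v_k(\om_s)^2-v_k(\om_0)^2-N_s\leq2^kV_k^2-N_s .
\]
Integrating \eqref{pointwise} along the path, we get for $s\leq\sigma_k$
\[
\int_0^s\Gamma(w_k)(\om_u)du\leq2^k\big(\kappa+2B_k+2V_k^2\big)-2N_s .
\]
Take $s=\sigma_k\wedge\zeta_n$, where $(\zeta_n)$ is a localizing sequence for $N$. Then $E_\om[N_s]=0$ by optional stopping. Letting $n\to\infty$, monotone convergence gives
\[
2^{-k}E_\om\Big[\int_0^{\sigma_k}\Gamma(w_k)(\om_u)du\Big]\leq\kappa+2E_\om[B_k]+2E_\om[V_k^2].
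\]
The claim follows from \eqref{Bk} and Lemma \ref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $\om$ outside the null sets met above and such that \eqref{birk} holds for $\Gamma(h)$. Fix $\kappa>\|h\|_\nu^2$. By \eqref{birk}, $P_\om(\sigma_k=2^k)\to1$. By Lemma \ref{corr},
\[
A_s(h)=M_s(w_k)+2^{-k}\int_0^s(\rho v_k)(\om_u)du-v_k(\om_s)+v_k(\om_0).
\]
Since $\int_0^{\sigma_k}\rho(\om_u)du\leq(1+\kappa)2^k$, this implies
\[
2^{-k/2}\sup_{s\leq\sigma_k}|A_s(h)-M_s(w_k)|\leq(3+\kappa)V_k .
\]
The right-hand side tends to zero in $P_\om$--probability by Lemma \ref{small}. Doob's inequality and Lemma \ref{bracket} give, for all $a>0$,
\[
\limsup_{k\to\infty}P_\om\Big(\sup_{s\leq\sigma_k}|M_s(w_k)|>a2^{k/2}\Big)\leq\frac{\kappa}{a^2}.
\]
As the bound is continuous in $a$, these three facts yield
\[
\limsup_{k\to\infty}P_\om\Big(\sup_{s\leq2^k}|A_s(h)|>a2^{k/2}\Big)\leq\frac{\kappa}{a^2}\qquad\forall a>0 .
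\]
For $2^{k-1}<t\leq2^k$ we use this estimate with $a/\sqrt2$ in place of $a$. Finally we let $\kappa\downarrow\|h\|_\nu^2$.
\end{proof}

\section{Invariance principle for forms and proof of Theorem \ref{teo4}}\label{abstractIP}
We use the martingale invariance principle in the following form \cite[Chapter VIII, Section 3]{JS}. Let $N^\e$ be square integrable $\R^d$--valued martingales started at zero. Suppose that, for all $t,\delta>0$, the following limits hold in probability: the predictable bracket $\la N^\e\ra_t$ tends to $tC$ for a deterministic matrix $C$, and the compensator of $\sum_{s\leq t}|\Delta N^\e_s|^2\one_{\{|\Delta N^\e_s|>\delta\}}$ tends to zero. Then $N^\e$ converges in law to the Brownian motion with covariance matrix $C$.

\begin{Proposition}\label{IP}
(i) Let $\chi\in\cH_{\rm pot}$. For $\pi$--a.e.\ $\om$, $t^{-1/2}\sup_{s\leq t}|A_s(\chi)|\to0$ in $P_\om$--probability as $t\to\infty$.

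(ii) Let $h=(h_1,\dots,h_d)\in\cH^d$ and $\Phi_i:=h_i-\Pi h_i$. For $\pi$--a.e.\ $\om$, under $P_\om$ the process $(\e A_{t/\e^2}(h))_{t\geq0}$ converges in law to the Brownian motion with covariance matrix $C_{ij}:=\la\Phi_i,\Phi_j\ra_\nu$.
\end{Proposition}
\begin{proof}
(i) Choose bounded functions $g_n$ with $\|\chi-\nabla g_n\|_\nu\to0$. We have $|A_s(\nabla g_n)|\leq2\|g_n\|_\infty$. Apply Proposition \ref{key} to the countably many forms $\chi-\nabla g_n$. For $\pi$--a.e.\ $\om$, all $n$ and all $a>0$, we get
\[
\limsup_{t\to\infty}P_\om\Big(\sup_{s\leq t}|A_s(\chi)|>2a\sqrt t\Big)\leq\frac{2\|\chi-\nabla g_n\|_\nu^2}{a^2}.
\]
Now let $n\to\infty$.

(ii) By (i), we may replace $h$ by $\Phi=(\Phi_1,\dots,\Phi_d)$. Each $\Phi_i$ is orthogonal to the gradients of test functions, so $\dv\Phi_i=0$ by \eqref{parts}. Hence $N^\e_t:=\e A_{t/\e^2}(\Phi)$ is a square integrable martingale. By \eqref{birk}, its bracket at time $t$ tends a.s.\ to $tC$. Given an integer $K$, for $\e<\delta/K$ the compensator of the large jumps is at most
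\[
\e^2\int_0^{t/\e^2}\Gamma\big(|\Phi|\one_{\{|\Phi|>K\}}\big)(\om_s)ds .
\]
By \eqref{birk}, this tends to $t\,\||\Phi|\one_{\{|\Phi|>K\}}\|_\nu^2$, which vanishes as $K\to\infty$. The martingale invariance principle therefore applies under $\pi$--a.e.\ $P_\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo4}]
Let $S=Z$ be the state space of the chain, $r:=Q$ and $\iota(x,y):=(y,x)$. Then (R1) is reversibility, and (R2) holds because $\lambda_0=1$. Ergodicity, applied to level sets, gives (R3). The chain is realized as $\xi_n=\om_{T_n}$, where the jump times $T_n$ form a rate one Poisson process and $T_0=0$.

We have $\|\nabla g\|_\nu^2=2\pi(g\,(g-Qg))$. So $\nabla g\mapsto-2\pi(fg)$ is a well defined linear functional on gradients of bounded functions, with norm $\sqrt2\|f\|_{-1}$. By the Riesz theorem and \eqref{parts}, there is $\chi\in\cH_{\rm pot}$ with $\dv\chi=f$ and $\|\chi\|_\nu^2=2\|f\|_{-1}^2$. Setting $\gamma(x,y):=f(x)-\chi(x,y)$, we can write
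\[
\sum_{j<n}f(\xi_j)=\sum_{j<n}\gamma(\xi_j,\xi_{j+1})+A_{T_n}(\chi).
\]
Since $T_n/n\to1$, Proposition \ref{IP}--(i) shows that $n^{-1/2}\max_{j\leq n}|A_{T_j}(\chi)|\to0$ in probability, for $\pi$--a.e.\ starting point. The sum on the right is a martingale, because $\dv\gamma=0$. Its bracket is $\sum_{j<n}\Gamma(\gamma)(\xi_j)$, and $\pi(\Gamma(\gamma))=\|\chi\|_\nu^2-\pi(f^2)$. We conclude as in Proposition \ref{IP}--(ii), using Birkhoff's theorem for $(\xi_n)$ in place of \eqref{birk}.
\end{proof}

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{proof12}
Theorem \ref{teo1} is the case $\psi=0$, $\Psi=0$ of Theorem \ref{teo2}--(ii), so we only have to prove Theorem \ref{teo2}. We apply the previous sections with
\[
S:=\Om_0,\qquad\pi:=\cP_0,\qquad Z:=\R^d,\qquad r(\om,dz):=\sum_{y\in\hat\om}r_{0,y}(\om)\delta_y(dz).
\]
We set $\iota(\om,z):=(\theta_z\om,-z)$ if $z\in\hat\om$, and $\iota(\om,z):=(\om,z)$ otherwise. By (H3), under $P_\om$ the sum of the labels is the walk $X$ started at the origin, and $\om_t=\theta_{X_t}\om$. The walk started at $x$ in $\om$ is a translate of the walk started at $0$ in $\theta_x\om$. By \eqref{null}, it is then enough to prove all claims for $x=0$ and $\cP_0$--a.a.\ $\om$.

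The following two properties of $\cP_0$ are standard (cf.\ \cite[Sections 7 and 8]{F1}). We include the proof to show that no moment is needed.

\begin{Lemma}\label{palmlemma}
Conditions (R1) and (R3) hold.
\end{Lemma}
\begin{proof}
For a form $F\geq0$ and Borel sets $U,U'\subset\R^d$ let
\[
K(U,U'):=\bbE\Big[\sum_{x\in\hat\om\cap U}\ \sum_{y\in\hat\om\cap U'}c_{x,y}(\om)F(\theta_x\om,y-x)\Big].
\]
Take $U=[0,1)^d$. By \eqref{palm} and (H4), $K(U,\R^d)=m\,\nu(F)$ and $K(\R^d,U)=m\,\nu(F\circ\iota)$. By stationarity, $K(U,U+j)=K(U-j,U)$. Summing over $j\in\Z^d$ gives (R1).

Suppose that $\nabla g=0$ $\nu$--a.e. By \eqref{null} and (H5), for $\cP$--a.a.\ $\om$ the map $x\mapsto g(\theta_x\om)$ is constant on $\hat\om$. This set is a.s.\ nonempty by (H1) and (H2). The constant is a translation invariant function of $\om$, hence deterministic by (H1). Using \eqref{null} again, we get (R3).
\end{proof}

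Fix $\psi$ as in \eqref{psi} and set $h(\om,z):=z+\nabla\psi(\om,z)$, so that $h\in\cH^d$. Before explosion we have
\begin{equation}\label{dec}
X_t=A_t(h)-\psi(\om_t)+\psi(\om_0).
\end{equation}
Substitute $g=a\cdot\psi+g'$ in \eqref{varD}. Only functions $g'$ with $\nabla g'\in L^2(\nu)$ give a finite value. By \eqref{trunc}, with $\Phi$ as in Proposition \ref{IP},
\[
q(a)=\tfrac12\inf_{\chi\in\cH_{\rm pot}}\|a\cdot h+\chi\|_\nu^2=\tfrac12\|a\cdot\Phi\|_\nu^2 .
\]
Thus $q$ is a quadratic form and $2D_{ij}=\la\Phi_i,\Phi_j\ra_\nu$. If the walk is non-explosive, Proposition \ref{IP}--(ii) gives
\begin{equation}\label{Ah}
(\e A_{t/\e^2}(h))_{t\geq0}\Longrightarrow W\qquad\text{under $P_\om$, for $\cP_0$--a.a.\ $\om$}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Proof of Item (i)}. By \eqref{dec} and \eqref{Ah}, it suffices to show that the family $(\psi(\om_t))_{t>0}$ is tight under $P_\om$, for $\cP_0$--a.a.\ $\om$. Let $T_tg(\om):=E_\om[g(\om_t)]$. By Lemma \ref{rev}, $(T_t)$ is a strongly continuous symmetric Markov semigroup on $L^2(\cP_0)$. For such semigroups, Stein's maximal theorem \cite[Chapter III]{St} states that
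\[
\big\|\sup_{t>0}|T_tg|\big\|_{L^2(\cP_0)}\leq C\|g\|_{L^2(\cP_0)} .
\]
For bounded $g$ the map $t\mapsto T_tg(\om)$ is right-continuous, so the supremum can be taken over rational $t$. Choose $g=\one_{\{|\psi|>K\}}$. The functions $\om\mapsto\sup_tP_\om(|\psi(\om_t)|>K)$ then tend to zero in $L^2(\cP_0)$ as $K\to\infty$. They decrease in $K$, so they tend to zero almost surely. This is the required tightness.

\smallskip\noindent
$\bullet$ {\bf Proof of Item (ii)}. We first exclude explosion. Let $r^{(n)}_{x,y}:=r_{x,y}\one_{\{r_x\leq n,\ r_y\leq n\}}$, and let $P^{(n)}$ refer to the process with these rates. It satisfies (R1). Its total jump rate is at most $n$, so it satisfies (R2). Let $\zeta_R$ be the first time the walk is at a site of norm larger than $R$. By \eqref{dec},
\[
|X_s|\leq|A_s(h)|+|A_s(\nabla\Psi)|+2\Psi(\om_0).
\]
Hence Lemma \ref{LZ} gives, for every $n$,
\begin{equation}\label{exit}
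P^{(n)}_\pi(\zeta_R\leq t)\leq\frac{63\,t}{R^2}\Big(\sum_{i=1}^d\|h_i\|_\nu^2+\|\nabla\Psi\|_\nu^2\Big)+\cP_0(\Psi>R/6).
\end{equation}
The probability $P^{(n)}_\om(\zeta_R\leq t)$ is a sum over the finite sequences of sites that the walk can visit up to time $\zeta_R$. Each term is a continuous function of finitely many rates $r^{(n)}_{x,y}$ and total rates $\sum_yr^{(n)}_{x,y}$. These converge to $r_{x,y}$ and $r_x$ as $n\to\infty$. By Fatou's lemma, \eqref{exit} holds for the original walk as well. A ball contains finitely many sites, each with finite total rate. So explosion before time $t$ a.s.\ forces $\zeta_R\leq t$ for all $R$. Letting $R\to\infty$ in \eqref{exit}, we see that this event has probability zero.

Now \eqref{Ah} holds. Moreover $\nabla\Psi\in\cH_{\rm pot}$, by \eqref{major} and \eqref{trunc}. Since $|\psi(\om_s)|\leq\Psi(\om_0)+|A_s(\nabla\Psi)|$, Proposition \ref{IP}--(i) shows that $t^{-1/2}\sup_{s\leq t}|\psi(\om_s)|\to0$ in $P_\om$--probability, for $\cP_0$--a.a.\ $\om$. Together with \eqref{dec} and \eqref{Ah}, this proves \eqref{qip}.\qed

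\section{Proof of Theorem \ref{teo3}}\label{proof3}
We use the ergodic theorem for stationary random measures (see \cite[Section 12.2]{DV} and \cite[Proposition 3.1]{F1}), which only requires (H1), (H2) and (H3). It states that, for each bounded measurable $g:\Om_0\to\R$, there is a translation invariant measurable set of full probability on which
\begin{equation}\label{erg}
\lim_{\e\downarrow0}\int d\mu^\e_\om(x)\,\varphi(x)\,g(\theta_{x/\e}\om)=m\,\bbE_0[g]\int\varphi(x)dx\qquad\forall\varphi\in C_c(\R^d).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Typical environments}. We discard the translation invariant null set where the walk can explode. For $\om\in\Om_0$ and $n\geq1$ let
\[
\delta_n(\om):=\sup_{s\geq n}\ \sup_G\big|E^\om_0[G(X_s/\sqrt s)]-E[G(W_1)]\big|\leq2 ,
\]
where $G$ varies among the $1$--Lipschitz functions with $|G|\leq1$. Both suprema can be restricted to countable sets, so $\delta_n$ is measurable. By Theorem \ref{teo2}--(i), $\delta_n\downarrow0$ $\cP_0$--a.s., and therefore $\bbE_0[\delta_n]\to0$. We define $\Om_{\rm typ}$ by two requirements: $\delta_n(\theta_x\om)\to0$ for all $x\in\hat\om$, and \eqref{erg} holds for $g=1$ and for each $g=\delta_n$. This set is translation invariant and has probability one.

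From now on $\om\in\Om_{\rm typ}$. The first requirement gives Item (iv) for the semigroup. The claim for the resolvent follows by dominated convergence.

\smallskip\noindent
$\bullet$ {\bf Tails}. By \eqref{erg} with $g=1$, there is $C(\om)$ such that $\mu_\om(\{|x|\leq R\})\leq C(\om)R^d$ for all $R\geq1$. The same bound then holds for $\mu^\e_\om$, for all $\e\leq1$. Let $v$ be a continuous function with $|v(x)|\leq C(1+|x|)^{-d-1}$. Summing over dyadic shells, we get
\begin{equation}\label{tail}
\lim_{R\to\infty}\ \sup_{\e\leq1}\int_{|x|>R}\big(|v|+v^2\big)\,d\mu^\e_\om=0 .
\end{equation}
Split $v$ into a function in $C_c(\R^d)$ and a tail. Then \eqref{tail} shows that $\int v\,d\mu^\e_\om\to m\int v\,dx$, and that the restrictions of $v$ to $\e\hat\om$ converge strongly to $v$. This applies to $v=P_tf$ and $v=R_\lambda f$ for $f\in C_c(\R^d)$, since these functions decay faster than any power.

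\smallskip\noindent
$\bullet$ {\bf Convergence of semigroups and resolvents}. Let $t>0$, and let $f$ be bounded and Lipschitz. If $t/\e^2\geq n$, then
\[
|P^\e_{\om,t}f(x)-P_tf(x)|\leq C(f,t)\,\delta_n(\theta_{x/\e}\om)\qquad\forall x\in\e\hat\om .
\]
We apply \eqref{erg} with $g=\delta_n$ and then let $n\to\infty$. For every $R$ this gives
\begin{equation}\label{local}
\lim_{\e\downarrow0}\int_{|x|\leq R}|K^\e f-Kf|\,d\mu^\e_\om=0 ,
\end{equation}
where $(K^\e,K)=(P^\e_{\om,t},P_t)$. The case $t=0$ is trivial. By uniform approximation, \eqref{local} extends to all $f\in C_c(\R^d)$. By dominated convergence in $t$, it also holds for $(K^\e,K)=(\lambda R^\e_{\om,\lambda},\lambda R_\lambda)$.

To remove the restriction $|x|\leq R$, we may assume $f\geq0$. By reversibility and non-explosion, $\int K^\e f\,d\mu^\e_\om=\int f\,d\mu^\e_\om$. Hence
\[
\int|K^\e f-Kf|\,d\mu^\e_\om=\int(f-Kf)\,d\mu^\e_\om+2\int(Kf-K^\e f)_+\,d\mu^\e_\om .
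\]
The first term on the right tends to $m\int(f-Kf)dx=0$. The second tends to zero by \eqref{local} and \eqref{tail}, because $(Kf-K^\e f)_+\leq Kf$. This proves the limit in Item (iii) for $p=1$. The case $p=2$ follows since $|K^\e f-Kf|\leq2\|f\|_\infty$. As the restrictions of $Kf$ converge strongly to $Kf$, we also get $K^\e f\to Kf$.

\smallskip\noindent
$\bullet$ {\bf Convergence of solutions}. The resolvents are self-adjoint, with norm at most $1/\lambda$. Let $f_\e\toup f$ and $\varphi\in C_c(\R^d)$. By Item (iii),
\[
\la u_\e,\varphi\ra_\e=\la f_\e,R^\e_{\om,\lambda}\varphi\ra_\e\to\la f,R_\lambda\varphi\ra=\la u,\varphi\ra ,
\]
so $u_\e\toup u$. Now let $f_\e\to f$ and $g_\e\toup g$. We have just shown that $R^\e_{\om,\lambda}g_\e\toup R_\lambda g$. Therefore
\[
\la u_\e,g_\e\ra_\e=\la f_\e,R^\e_{\om,\lambda}g_\e\ra_\e\to\la f,R_\lambda g\ra=\la u,g\ra ,
\]
so $u_\e\to u$. This proves Item (i).

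\smallskip\noindent
$\bullet$ {\bf Convergence of flows and energies}. Here we argue as in \cite{F1}. Taking $v=u_\e$ in \eqref{eq1} gives $\cE^\e_\om(u_\e,u_\e)\leq\lambda^{-1}\la f_\e,f_\e\ra_\e$, which stays bounded. Take $v=\varphi$ in \eqref{eq1} if $f_\e\toup f$, and $v=g_\e$ if $f_\e\to f$. By Item (i), the right-hand side converges to $\la f-\lambda u,\varphi\ra$ or to $\la f-\lambda u,g\ra$, respectively. By \eqref{eq2}, these limits are $\cE(u,\varphi)$ and $\cE(u,g)$. The choice $g_\e=u_\e$ gives the convergence of the energies. This proves Item (ii).\qed

\end{document}
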